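\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[Ricci curvature and the $L^2$ distance on moduli space]{Ricci
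curvature, collapse, and the $L^2$ distance on the moduli space of
Riemannian metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On the moduli space of all Riemannian metrics on a closed manifold, the
$L^2$ distance is known to detect only the total volume. We show that it
detects the whole geometry once paths are required to obey a lower Ricci
bound. In every dimension, the resulting distance separates isometry
classes and controls the Gromov--Hausdorff distance by a H\"older
estimate. Its Cauchy sequences converge, with no loss of volume, to
disjoint unions of noncollapsed Ricci limit spaces. As applications, we
show that Einstein metrics cannot collapse within bounded $L^2$ distance,
and we extend Brock's upper bound for the volume of a mapping torus to
fibers of any dimension. In dimension three we prove a converse, which
describes the Cauchy sequences in terms of the Ricci flow.
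\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In this paper, we show that the $L^2$ length of a path of Riemannian
metrics controls how much the geometry changes along it, provided that
the Ricci curvature stays bounded from below. No upper curvature bound
and no noncollapsing assumption are imposed on the path; noncollapsing is
one of the conclusions.

Let $M$ be a closed connected manifold of dimension $n\ge2$. For
$\kappa\ge0$, let $\M_\kappa$ be the set of smooth metrics on $M$ with
$\Ric\ge-(n-1)\kappa$. The $L^2$ length of a path of metrics is
\[
 L(g_t)=\int_0^1\Big(\int_M|g_t'|_{g_t}^2\,d\mu_{g_t}\Big)^{1/2}dt .
\]
Let $\D$ be any group of diffeomorphisms of $M$ that contains those
homotopic to the identity. Thus $\M_\kappa/\D$ may be a moduli space, an
oriented moduli space, or a Teichm\"uller space. We define
$d_\kappa([g_0],[g_1])\in[0,\infty]$ to be the infimum of the lengths of
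paths \emph{in $\M_\kappa$} from $g_0$ to the $\D$-orbit of $g_1$. Our
main result is the following (Theorems \ref{thm:gh}, \ref{thm:metric},
\ref{thm:completion}, \ref{thm:diam} and \ref{thm:torus}).

\begin{theorem*}\
\begin{enumerate}
\item The distance $d_\kappa$ separates the points of $\M_\kappa/\D$.
Given $D,v>0$, there are $\epsilon,C>0$, depending only on
$n,\kappa,D,v$, such that if $\diam(g_0)\le D$, $\Vol(g_0)\ge v$ and
$d_\kappa([g_0],[g_1])<\epsilon$, then
\[
 d_{GH}(g_0,g_1)\le C\,d_\kappa([g_0],[g_1])^{2/(n+1)} .
\]
\item Every $d_\kappa$-Cauchy sequence converges, without loss of volume,
to an at most countable disjoint union of noncollapsed Ricci limit
spaces.
\item Along any path of unit-volume metrics with $\Ric\ge0$,
\[
 \diam(g_1)\le16^n\,e^{C(n)L(g_t)}\diam(g_0).
\]
\item Let $M$ be oriented, let $\varphi$ be an orientation-preserving
diffeomorphism, and let $g_t$ be a path in $\M_1$ with
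$g_1=\varphi^*g_0$. Then the simplicial volume of the mapping torus
$M_\varphi$ satisfies
\[
 \|M_\varphi\|_\Delta\le C(n)\,\max_t\sqrt{\Vol(g_t)}\;L(g_t).
\]
\end{enumerate}
\end{theorem*}

The $L^2$ metric on the manifold $\M$ of all metrics was used by Ebin
\cite{Ebi70} in his slice theorem, and on hyperbolic surfaces it gives
the Weil--Petersson metric \cite{Tro92}. Clarke \cite{Cla13} computed its
distance function and proved that its completion is CAT(0). In
\cite[\S6]{Cla13} he posed three problems: to find subsets of $\M$ on
which $L^2$ convergence implies Gromov--Hausdorff convergence, to decide
whether the distance separates the points of $\M/\D$, and to describe the
completion of this quotient. Mio \cite{Mio26} recently answered the
second in the negative: any two orbits of equal volume are at distance
zero. So the distance of the ambient space $\M$ is of no use on any
$\D$-invariant subset, and the problems only have content if the paths
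are constrained as well. Parts (1) and (2) address all three under a
lower Ricci bound. For $n\ge3$, a lower scalar curvature bound does not
suffice for the estimate in (1); see Remark \ref{rmk:scalar}.

The first application is to Einstein metrics (Theorem
\ref{thm:einstein}). In dimension two, Masur \cite{Mas76} showed that the
Weil--Petersson completion adds surfaces with cusps. In dimension four,
Anderson \cite{And92} described the $L^2$ completion of the Einstein
moduli space by orbifolds and cusps, with collapse at infinite distance.
(His paper is phrased in terms of the ambient distance. For the reason
just given, we use the path distance.) We prove in every dimension that a
\emph{bounded} sequence in the Einstein moduli space subconverges, with no
loss of volume, to an Einstein space with singularities in codimension at
least four. In particular, every collapsing sequence of unit-volume
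Ricci-flat metrics goes to infinite distance, and its Laplace eigenvalues
decay at most exponentially in that distance. This is a converse to the
prediction of the distance conjecture of Ooguri--Vafa \cite{OV07}.

The closest earlier results in higher dimensions that we know of concern
polarized Calabi--Yau manifolds. For one-parameter degenerations, finite
Weil--Petersson distance is equivalent to bounded diameter, by work of
Wang, Tosatti and Takayama \cite{Wan97,Tos15,Tak15}; see also
\cite{Zha16}. Lee \cite{Lee16} raised the question of a diameter bound
along arbitrary real curves of finite length, and observed that it would
follow from a Hodge-theoretic conjecture of Wang. A proof of that
conjecture was recently given by Monnee \cite{Mon26}. Our argument needs
no complex structure. It applies equally when the K\"ahler class varies,
and to metrics with holonomy $G_2$ or $\mathrm{Spin}(7)$.

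For hyperbolic surfaces, part (4) is Brock's upper bound \cite{Bro03} for
the volume of a fibered $3$-manifold in terms of Weil--Petersson
translation length. The dependence on the genus is the one found by
Brock--Bromberg and Kojima--McShane \cite{BB16,KM18}, although our
constant is worse than theirs and that of Rudd \cite{Rud26}.

In dimension three we also prove a converse to (2) (Theorem
\ref{thm:three} and Corollary \ref{cor:three}). For example, on $S^3$ the
points of positive volume in the completion of $(\M_0/\D,d_0)$ are
exactly the Ricci flows on $S^3\times(0,T)$ with $\Ric\ge0$ and bounded
diameter. In higher dimensions we do not determine which limit spaces
occur, nor whether the limit space determines the point of the
completion.

The main difficulty is that an integral bound on $g_t'$ says nothing about
any individual geodesic. We therefore replace each point by a probability
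measure spread over a ball, as in Gromov's smoothing technique
\cite{Gro82}. The proof of the Cheeger--Colding segment inequality
\cite{CC96} shows that these measures move slowly in total variation, on
average, with constants that do not see collapsing. The idea of using the
segment inequality to control distances along a deformation appears in
Colding--Naber \cite{CoN12} and Kapovitch--Wilking \cite{KW11} for flows
of vector fields, and in Tian--Wang \cite{TW15} for the Ricci flow. Here
the deformation satisfies no equation.

Section \ref{sec:prelim} collects the facts we need about volume forms
and comparison geometry. Section \ref{sec:gh} contains the basic estimate
and the proof of (1). In Section \ref{sec:completion} we prove (2) and
(3) and treat Einstein metrics. Section \ref{sec:torus} is devoted to
(4), and Section \ref{sec:three} to dimension three. Some remaining
questions are listed in Section \ref{sec:outlook}.

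\section{Preliminaries}\label{sec:prelim}

\subsection{Paths of metrics}\label{sec:paths}

Paths are piecewise smooth, and after a reparametrization we may take
them to be smooth. Given a path $g_t$, $t\in[0,1]$, we write $h_t:=g_t'$
and $L:=L(g_t)$. The volume measure and the distance function of $g_t$
are $\mu_t$ and $\rho_t$, its open balls are $B_t(x,r)$, and
$V_t(x,r):=\mu_t(B_t(x,r))$. Norms of $h_t$ are taken with respect to
$g_t$. Since $\D$ preserves lengths, $d_\kappa$ satisfies the triangle
inequality. It is finite if $\kappa>0$, because any path lies in
$\M_\kappa$ once it is multiplied by a large constant. We set
\[
 \K(\kappa,D,v):=\{g\in\M_\kappa\mid\diam(g)\le D,\ \Vol(g)\ge v\}.
\]

The first lemma lets us compare integrals taken at different times. It
uses no curvature bound.

\begin{lemma}\label{lem:volume}
For any path, $|\sqrt{\Vol(g_s)}-\sqrt{\Vol(g_t)}|\le\sqrt n\,L/4$.
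Moreover, there is a Borel set $G\subseteq M$ such that for all $s,t$, we
have $\mu_t(M\setminus G)\le nL^2$, and $\mu_s\le9\mu_t$ on $G$.
Consequently, for any Borel family of functions $f_t\ge0$,
\begin{equation}\label{eq:mink}
 \Big\|\int_0^1f_t\,dt\Big\|_{L^2(G,\mu_s)}
 \le3\int_0^1\|f_t\|_{L^2(M,\mu_t)}\,dt .
\end{equation}
\end{lemma}

\begin{proof}
Let $w_t:=(d\mu_t/d\mu_0)^{1/2}$ and $W:=\int_0^1|w_t'|\,dt$. Since
$w_t'=\frac14(\tr h_t)w_t$ and $|\tr h_t|\le\sqrt n\,|h_t|$, Minkowski's
inequality gives $\|W\|_{L^2(\mu_0)}\le\sqrt n\,L/4$. The first claim
follows from $|w_s-w_t|\le W$.

Put $G:=\{W\le1/2\}$. On $G$ we have $1/2\le w_t\le3/2$. Off $G$ we have
$w_t\le1+W\le3W$, so $\mu_t(M\setminus G)\le9nL^2/16$. Another
application of Minkowski's inequality gives \eqref{eq:mink}.
\end{proof}

\subsection{Comparison geometry}\label{sec:comparison}

Fix $g\in\M_\kappa$. Let $\hat M$ be either $M$ or its universal cover,
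and let $F\subseteq\hat M$ be a bounded Borel fundamental domain, so that
$F=M$ in the first case. Tensors on $M$ are lifted to $\hat M$ without
change of notation. In this subsection $0<r\le R$, and $C$ depends only on
$n$ and an upper bound for $\kappa R^2$.

The Bishop--Gromov inequality gives
\begin{equation}\label{eq:bg}
 V(x,R)\le C(R/r)^nV(x,r),\qquad
 V(y,r)\le CV(x,r)\ \text{ if }\rho(x,y)\le r .
\end{equation}
If a kernel $Q\ge0$ on $\hat M\times\hat M$ is invariant under the
diagonal action of the deck group, then tiling $\hat M$ by translates of
$F$ shows that
\begin{equation}\label{eq:swap}
 \int_F\int_{\hat M}Q(x,y)\,d\mu(y)\,d\mu(x)
 =\int_F\int_{\hat M}Q(y,x)\,d\mu(y)\,d\mu(x).
\end{equation}
From \eqref{eq:bg} and \eqref{eq:swap} we get, for any $f\ge0$ on $M$,
\begin{equation}\label{eq:avg}
 \int_F\Big(\fint_{B(x,r)}f\,d\mu\Big)d\mu(x)\le C\int_Mf\,d\mu .
\end{equation}

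If $y$ is not in the cut locus of $x$, which is a null set, let
$\gamma_{xy}$ be the minimal geodesic from $x$ to $y$, and let
$\gamma^+_{xy}$ be the half of it that ends at $y$. Integrals over curves
are with respect to arc length. The next lemma is the main step in the
proof of \cite[Thm.~2.11]{CC96}.

\begin{lemma}\label{lem:segment}
If $E\subseteq B(x,R)$ is a Borel set and $f\ge0$, then
\[
 \int_E\Big(\int_{\gamma^+_{xy}}f\Big)d\mu(y)
 \le C\diam(E)\int_{B(x,R)}f\,d\mu .
\]
\end{lemma}

\begin{proof}
Write $d\mu=J(\tau,\theta)\,d\tau\,d\theta$ in polar coordinates about
$x$, up to the cut locus. By Jacobian comparison,
$J(\tau,\theta)\le CJ(\sigma,\theta)$ for $\tau/2\le\sigma\le\tau\le R$.
Hence
\[
 J(\tau,\theta)\int_{\tau/2}^\tau f(\sigma,\theta)\,d\sigma
 \le C\int_0^{\min(R,\mathrm{cut}(\theta))}
 f(\sigma,\theta)J(\sigma,\theta)\,d\sigma .
\]
A minimal geodesic meets $E$ in a set of length at most $\diam(E)$.
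Integrating over $(\tau,\theta)\in E$ gives the claim.
\end{proof}

By Gromov's theorem, any pointed sequence $(M,g_k,p_k)$ with
$g_k\in\M_\kappa$ subconverges in the pointed Gromov--Hausdorff sense to
a space $(X,p)$. We call $X$ a \emph{noncollapsed Ricci limit space} if
$\liminf V_k(p_k,1)>0$. In that case
\begin{equation}\label{eq:volconv}
 V_k(p_k,R)\to\HH^n(B(p,R))\quad\text{for all }R>0,
\end{equation}
by \cite{Col97} and \cite[Thm.~5.9]{CC97}. If in addition the $g_k$ are
Einstein with a fixed Einstein constant, then $X$ is a smooth Einstein
manifold outside a closed set of Hausdorff codimension at least four
\cite{CN15}.

\section{$d_\kappa$ controls $d_{GH}$}\label{sec:gh}

Throughout this section, $g_t$ is a path in $\M_\kappa$. We first
estimate the rate of change of an averaged distance function. We then
deduce that $\rho_t$ itself is almost constant outside a set of small
volume.

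\subsection{Averaged distances}\label{sec:averaged}

We keep the conventions of \S\ref{sec:comparison} on $\hat M$, $r$, $R$
and $C$. The function $t\mapsto\rho_t(x,y)$ is Lipschitz. It lies below
the $g_t$-length of any fixed curve from $x$ to $y$, and touches it at
times when that curve is minimal. Therefore, for every $x$ and almost
every $(t,y)$,
\begin{equation}\label{eq:firstvar}
 |\partial_t\rho_t(x,y)|\le I_t(x,y):=\int_{\gamma_{xy}}|h_t|,
\end{equation}
where $\gamma_{xy}$ is the minimal geodesic of $g_t$.

For $x\in\hat M$, define
\[
 u_t^x(y):=\max\Big(1-\frac{\rho_t(x,y)}r,\,0\Big),\qquad
 Z_t(x):=\int u^x_t\,d\mu_t,\qquad
 m^x_t:=\frac{u^x_t\,\mu_t}{Z_t(x)} .
\]
Then $m_t^x$ is a probability measure on $B_t(x,r)$. Since $u_t^x\ge1/2$
on $B_t(x,r/2)$,
\begin{equation}\label{eq:Z}
 C^{-1}V_t(x,r)\le Z_t(x)\le V_t(x,r).
\end{equation}
The density of $m_t^x$ with respect to $\mu_0$ is Lipschitz in $t$,
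uniformly in $y$. We may thus differentiate under the integral sign for
almost every $t$, and we do so without further comment. Set
\[
 a_t(x):=\fint_{B_t(x,r)}\Big(\frac{I_t(x,y)}r+|h_t|(y)\Big)d\mu_t(y).
\]
This function is invariant under the deck group, so it descends to $M$.

\begin{lemma}\label{lem:key}
The following estimates hold, where $\|\cdot\|_\TV$ is the total
variation norm.
\begin{enumerate}
\item $\|m^x_t-m^y_t\|_\TV\le C\rho_t(x,y)/r$ for all $x,y,t$.
\item $|\partial_t\log Z_t(x)|+\|\partial_tm^x_t\|_\TV\le Ca_t(x)$ for
every $x$ and almost every $t$.
\item $\|a_t\|_{L^p(M,\mu_t)}\le C\|h_t\|_{L^p(M,\mu_t)}$ for $p=1,2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) we may assume $\rho_t(x,y)\le r$. Then
\[
 \int|u^x_t-u^y_t|\,d\mu_t\le\frac{\rho_t(x,y)}r\,V_t(x,2r)
 \le C\,\frac{\rho_t(x,y)}r\,Z_t(x),
\]
and normalizing the two measures costs a factor of at most $2$.

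By \eqref{eq:firstvar} and $\partial_t\mu_t=\frac12(\tr h_t)\mu_t$, we
have $\|\partial_t(u^x_t\mu_t)\|_\TV\le CV_t(x,r)\,a_t(x)$. Together with
\eqref{eq:Z}, this gives (2).

For (3), put $f:=|h_t|^p$. The geodesics involved have length less than
$r$, so by Jensen's inequality,
\[
 a_t(x)^p\le C\fint_{B_t(x,r)}\Big(f(y)+\frac1r\int_{\gamma^+_{xy}}f
 +\frac1r\int_{\gamma^+_{yx}}f\Big)d\mu_t(y).
\]
Integrate over $x\in F$. The first term contributes at most
$C\int_Mf\,d\mu_t$, by \eqref{eq:avg}. By Lemma \ref{lem:segment} with
$E=B_t(x,r)$, the second contributes at most $C$ times as much as the
first. In the third, we replace the normalizing factor $V_t(x,r)^{-1}$ by
$CV_t(y,r)^{-1}$ and exchange $x$ and $y$ using \eqref{eq:swap}. This
turns it into the second.
\end{proof}

For the rest of the section, $\hat M=M$. Put $\rho^R_t:=\min(\rho_t,R)$
and
\[
 b_t(x):=\Big(\fint_{B_t(x,9R)}|h_t|^2\,d\mu_t\Big)^{1/2},\qquad
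 \alpha:=\int_0^1a_t\,dt,\qquad\beta:=\int_0^1b_t\,dt .
\]
By Lemma \ref{lem:key}(3), \eqref{eq:avg} and \eqref{eq:mink}, we have
for all $s$
\begin{equation}\label{eq:alphabeta}
 \|\alpha\|_{L^2(G,\mu_s)}+\|\beta\|_{L^2(G,\mu_s)}\le CL .
\end{equation}

\begin{lemma}\label{lem:distortion}
For all $x,y\in M$ and $s,t\in[0,1]$,
\[
 |\rho^R_s(x,y)-\rho^R_t(x,y)|
 \le Cr\Big(1+\alpha(x)+\alpha(y)+(R/r)^{(n+1)/2}\beta(x)\Big).
\]
\end{lemma}

\begin{proof}
The averaged distance
\[
 \tilde\rho_t:=\iint\rho^R_t(z,w)\,dm^x_t(z)\,dm^y_t(w)
\]
differs from $\rho^R_t(x,y)$ by at most $2r$. It is therefore enough to
show that
\begin{equation}\label{eq:tilde}
 |\partial_t\tilde\rho_t|
 \le Cr\Big(a_t(x)+a_t(y)+(R/r)^{(n+1)/2}b_t(x)\Big).
\end{equation}

The derivative has three terms. In the first, a $1$-Lipschitz function of
$z$ is integrated against $\partial_tm^x_t$. This signed measure has total
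mass zero and is supported in the closure of $B_t(x,r)$. So the term is at
most $r\|\partial_tm_t^x\|_\TV\le Cr\,a_t(x)$. The term containing
$\partial_tm^y_t$ is at most $Cr\,a_t(y)$ for the same reason.

The remaining term is bounded by
\[
 P:=\iint_{\rho_t(z,w)\le R}I_t(z,w)\,dm^x_t(z)\,dm^y_t(w),
\]
which vanishes unless $\rho_t(x,y)<3R$. In that case, the Cauchy--Schwarz
inequality gives
\[
 P^2\le R\iint\Big(\int_{\gamma^+_{zw}}|h_t|^2
 +\int_{\gamma^+_{wz}}|h_t|^2\Big)dm^x_t(z)\,dm^y_t(w).
\]
For the first summand, fix $z$ and apply Lemma \ref{lem:segment} to
$E=B_t(y,r)\subseteq B_t(z,5R)$. For the second, fix $w$ and apply it to
$E=B_t(x,r)\subseteq B_t(w,5R)$. Both balls of radius $5R$ lie in
$B_t(x,9R)$. Using \eqref{eq:Z} and then \eqref{eq:bg}, we obtain
\[
 P^2\le CRr\Big(\frac1{V_t(x,r)}+\frac1{V_t(y,r)}\Big)
 \int_{B_t(x,9R)}|h_t|^2\,d\mu_t\le CRr\,(R/r)^n\,b_t(x)^2 .
\]
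This proves \eqref{eq:tilde}.
\end{proof}

The following statement requires no bound on the diameter or the volume,
even at $t=0$.

\begin{theorem}\label{thm:lusin}
Let $g_t$ be a path in $\M_\kappa$ of length $L$, and let
$0<\epsilon\le R$. Then there is a Borel set $A\subseteq M$ such that for
all $s,t$, we have $\mu_s\le9\mu_t$ on $A$,
\[
 \mu_t(M\setminus A)\le C(n,\kappa R^2)\,(R/\epsilon)^{n+1}L^2,
 \qquad\text{and}\qquad
 |\rho^R_s-\rho^R_t|\le\epsilon\ \text{ on }A\times A .
\]
\end{theorem}

\begin{proof}
Let $r:=\epsilon/4C$, where $C\ge1$ is the constant of Lemma
\ref{lem:distortion}, and put
\[
 A:=G\cap\{\alpha\le1\}\cap\{\beta\le(r/R)^{(n+1)/2}\}.
\]
That lemma gives the bound on distances. The volume bound follows from
Lemma \ref{lem:volume}, \eqref{eq:alphabeta} and Chebyshev's inequality.
\end{proof}

\subsection{Proof that $d_\kappa$ controls $d_{GH}$}\label{sec:proofgh}

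In a noncollapsed manifold, a set of small volume cannot contain a ball
of definite size. This removes the exceptional set.

\begin{theorem}\label{thm:gh}
There are $\epsilon,C>0$, depending only on $n,\kappa,D,v$, with the
following property. If $g_t$ is a path in $\M_\kappa$ with
$g_0\in\K(\kappa,D,v)$ and $L\le\epsilon$, then for all $t$,
\[
 g_t\in\K(\kappa,2D,v/2)\qquad\text{and}\qquad
 d_{GH}(g_0,g_t)\le CL^{2/(n+1)} .
\]
\end{theorem}

\begin{proof}
We may assume $L>0$. For small $\epsilon$, Lemma \ref{lem:volume} gives
$\Vol(g_t)\ge v/2$. Let $[0,t_*]$ be the largest initial interval on
which $\diam(g_t)\le2D$. We apply \S\ref{sec:averaged} to this part of
the path, with $R:=2D$ and $r:=L^{2/(n+1)}$.

Here $\rho^R_t=\rho_t$ and $B_t(x,9R)=M$. Hence $\beta\le CL$
\emph{everywhere}, and so $(R/r)^{(n+1)/2}\beta\le C$. Let
$A:=G\cap\{\alpha\le1\}$. By Lemma \ref{lem:distortion},
\begin{equation}\label{eq:close}
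 |\rho_t-\rho_0|\le Cr\quad\text{on }A\times A .
\end{equation}
As before, $\mu_t(M\setminus A)\le CL^2=Cr^{n+1}$, while
$V_t(x,r)\ge C^{-1}r^n$ by \eqref{eq:bg}. Thus, for small $\epsilon$,
\begin{equation}\label{eq:dense}
 \mu_t(A\cap B_t(x,r))>0\quad\text{for all }x\in M .
\end{equation}
In particular, $A$ is $r$-dense for both $g_0$ and $g_t$. With
\eqref{eq:close}, this gives $d_{GH}(g_0,g_t)\le Cr$ for $t\le t_*$.
Finally, $\diam(g_{t_*})\le D+2Cr<2D$ if $\epsilon$ is small, so $t_*=1$.
\end{proof}

\begin{theorem}\label{thm:metric}
If $d_\kappa([g],[\hat g])=0$, then $g$ and $\hat g$ lie in the same
$\D$-orbit.
\end{theorem}

\begin{proof}
Theorem \ref{thm:gh} shows that the two metrics are isometric. We must
find an isometry in $\D$. Embed $M$ in a Euclidean space, and let $\Pi$ be
the nearest-point projection of a tubular neighborhood onto $M$. Consider
a short path from $g$ to $\varphi^*\hat g$, where $\varphi\in\D$. With
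$A$ and $r$ as in the last proof, define
\[
 \Phi_t(x):=\Pi\left(\frac{\int_Ay\,u^x_t(y)\,d\mu_t(y)}
 {\int_Au^x_t\,d\mu_t}\right).
\]
The denominator is positive by \eqref{eq:dense}. By \eqref{eq:close}, the
set $A\cap B_t(x,r)$ has $g$-diameter $O(r)$. So for small $r$, the map
$\Phi$ is defined and continuous on $[0,1]\times M$, and $\Phi_t(x)$ lies
within $g$-distance $O(r)$ of every point of that set.

It follows that $\Phi_0$ is uniformly close to the identity, so that
$\Phi_1$ is homotopic to the identity. It also follows, using
\eqref{eq:close} and \eqref{eq:dense} again, that
$\Phi_1\circ\varphi^{-1}:(M,\hat g)\to(M,g)$ changes distances by $O(r)$
and has $O(r)$-dense image.

Now take paths whose lengths tend to zero. A subsequence of the maps
$\Phi_1\circ\varphi^{-1}$ converges uniformly to an isometry $\iota$,
which is smooth by the Myers--Steenrod theorem. Far along the
subsequence, $\iota$ is homotopic to $\varphi^{-1}$. Hence $\iota\in\D$.
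\end{proof}

\begin{remark}\label{rmk:scalar}
For $n\ge3$, Theorem \ref{thm:gh} fails under a lower bound on the scalar
curvature. Let $g$ be Euclidean on a unit coordinate ball, and let $\chi$
be a cutoff function in this ball that equals $1$ for $|x|\le1/2$. Set
\[
 w:=\epsilon\chi\cdot(|x|^2+\delta^2)^{-(n-2)/4},\qquad
 g_t:=(1+tw)^{4/(n-2)}g,\qquad\log(1/\delta)=\epsilon^{-3/(n-2)} .
\]
The function $w$ is superharmonic for $|x|\le1/2$, so
$\scal(g_t)\ge\min\scal(g)-C\epsilon$. With $q:=2n/(n-2)$, we have
$\int w^q\le C\epsilon^q\log(1/\delta)\to0$ as $\epsilon\to0$. By
H\"older's inequality, $L\le C\|w\|_{L^q}\to0$. On the other hand,
$\diam(g_1)\ge C^{-1}\epsilon^{2/(n-2)}\log(1/\delta)\to\infty$.
\end{remark}

\section{The completion of $\M_\kappa/\D$}\label{sec:completion}

In this section we attach a limit space to each point of the completion.
Pinching a separating geodesic on a hyperbolic surface shows that this
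space can be noncompact and disconnected, so we need several base points.
Afterwards we strengthen the result in two cases: nonnegative Ricci
curvature, and Einstein metrics.

\subsection{Convergence without loss of volume}

\begin{definition}\label{dfn:conv}
Let $X=\bigsqcup_{i\in I}X_i$, where $I$ is at most countable and may be
empty. A sequence $g_k\in\M_\kappa$ \emph{converges to $X$ without loss
of volume} if there are points $p^i_k\in M$ such that
\begin{enumerate}
\item $(M,g_k,p^i_k)$ converges to the noncollapsed Ricci limit space
$X_i$;
\item $\rho_k(p^i_k,p^j_k)\to\infty$ for $i\ne j$;
\item $\Vol(g_k)\to\sum_i\HH^n(X_i)<\infty$.
\end{enumerate}
We call a sequence \emph{tight} if its volumes are bounded and
\[
 \lim_{v\to0}\ \limsup_{k\to\infty}\ \mu_k\{x\mid V_k(x,1)<v\}=0 .
\]
\end{definition}

The limit is unique up to isometry. Indeed, by (3) and
\eqref{eq:volconv}, any sequence of points whose unit balls have volume
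bounded from below stays, along a subsequence, at bounded distance from
one of the sequences $p^i_k$. Given two systems of base points, a diagonal
subsequence therefore matches them bijectively, and matched points have
isometric limits.

\begin{lemma}\label{lem:tight}
Every tight sequence has a subsequence that converges without loss of
volume.
\end{lemma}

\begin{proof}
For each integer $m\ge1$, choose a maximal $2$-separated subset of
$T^m_k:=\{x\mid V_k(x,1)\ge1/m\}$. It has at most $m\Vol(g_k)$ elements.
After passing to a diagonal subsequence, the number of elements is
eventually constant for each $m$, and we obtain countably many sequences
of points. After passing to another, each of these has a pointed limit,
all their mutual distances converge in $[0,\infty]$, and $\Vol(g_k)$
converges. Keep one sequence from each class of sequences at finite
distance. Then (1) and (2) hold.

Balls of a fixed radius about distinct base points are eventually
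disjoint, so $\sum_i\HH^n(X_i)\le\lim\Vol(g_k)$ by \eqref{eq:volconv}.
For fixed $m$, the set $T^m_k$ is covered by balls of a fixed radius about
finitely many base points, so
$\limsup\mu_k(T^m_k)\le\sum_i\HH^n(X_i)$. Tightness now gives (3).
\end{proof}

\begin{lemma}\label{lem:stable}
If $g_k$ converges to $X$ without loss of volume and
$d_\kappa([g_k],[\hat g_k])\to0$, then so does $\hat g_k$.
\end{lemma}

\begin{proof}
After pulling back $\hat g_k$, join it to $g_k$ by a path of length
$L_k\to0$. Apply Theorem \ref{thm:lusin} with $R_k\to\infty$ and
$\epsilon_k\to0$ so slowly that the volume of $M\setminus A_k$ tends to
zero for both metrics.

Fix $i$. By \eqref{eq:bg}, a $g_k$-ball of fixed radius at bounded
distance from $p^i_k$ has volume bounded from below, so it meets $A_k$
for large $k$. Thus $A_k$ is $o(1)$-dense in each $g_k$-ball of fixed
radius about $p_k^i$, and we may assume $p^i_k\in A_k$. The
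$\hat g_k$-ball of radius $2$ about $p^i_k$ contains
$A_k\cap B_k(p^i_k,1)$. Since $\hat\mu_k\ge\mu_k/9$ on $A_k$, its volume
is bounded from below. Hence $A_k$ is also $o(1)$-dense in each
$\hat g_k$-ball of fixed radius about $p^i_k$.

On $A_k$, the two distance functions truncated at $R_k$ differ by at most
$\epsilon_k$. So (1) and (2) hold for $\hat g_k$, with the same spaces
$X_i$. Condition (3) follows from Lemma \ref{lem:volume}.
\end{proof}

\begin{theorem}\label{thm:completion}
Every Cauchy sequence in $(\M_\kappa/\D,d_\kappa)$ converges without loss
of volume. The limit depends only on the point of the completion that the
sequence represents.
\end{theorem}

\begin{proof}
We claim that a Cauchy sequence $[g_k]$ is tight. Its volumes are bounded
by Lemma \ref{lem:volume}. Given $\eta>0$, fix $j$ so large that for each
$k\ge j$, after pulling back $g_k$, Theorem \ref{thm:lusin} with $R=1$
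and $\epsilon=1/4$ applies to a path from $g_j$ to $g_k$ and yields a set
$A_k$ with $\mu_k(M\setminus A_k)<\eta$.

Cover $M$ by $g_j$-balls $U_1,\dots,U_N$ of radius $1/4$. Each set
$A_k\cap U_l$ has $g_k$-diameter at most $3/4$. If it contains a point $x$
with $V_k(x,1)<v$, then its $g_k$-volume is less than $v$. Therefore
\[
 \mu_k\{x\mid V_k(x,1)<v\}\le\eta+Nv\qquad\text{for all }k\ge j,
\]
which proves the claim.

By Lemma \ref{lem:tight}, a subsequence $g_{k_l}$ converges to some $X$.
Since $d_\kappa([g_{k_l}],[g_l])\to0$, Lemma \ref{lem:stable} shows that
the whole sequence converges to $X$. The same lemma shows that equivalent
Cauchy sequences have the same limit.
\end{proof}

\subsection{Nonnegative Ricci curvature}

When $\kappa=0$, our constants do not depend on the scale, and we can
work at the scale of the diameter.

\begin{theorem}\label{thm:diam}
Every path in $\M_0$ satisfies
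\[
 \diam(g_1)\le16^n\diam(g_0)\,
 \exp\Big(C(n)\int_0^1\fint_M|h_t|\,d\mu_t\,dt\Big).
\]
If $\Vol(g_t)\ge v$ for all $t$, the exponent is at most
$C(n)L/\sqrt v$. In particular, a $d_0$-Cauchy sequence whose volumes do
not tend to zero has bounded diameter, and it converges in the
Gromov--Hausdorff sense to a compact noncollapsed Ricci limit space.
\end{theorem}

\begin{proof}
Let $D_t:=\diam(g_t)$, $\nu_t:=\mu_t/\Vol(g_t)$ and
$\Theta_t:=\iint\rho_t\,d\nu_t\,d\nu_t$. The balls of radius $D_t/4$
about the endpoints of a diameter are at distance at least $D_t/2$ from
each other, and each has $\nu_t$-measure at least $4^{-n}$. Hence
$16^{-n}D_t\le\Theta_t\le D_t$.

We have $\|\partial_t\nu_t\|_\TV\le\sqrt n\int|h_t|\,d\nu_t$. Lemma
\ref{lem:segment} with $E=M$, applied to both halves of each geodesic,
gives $\iint I_t\,d\nu_t\,d\nu_t\le CD_t\int|h_t|\,d\nu_t$. Thus
$|\partial_t\log\Theta_t|\le C(n)\int|h_t|\,d\nu_t$, and the estimate
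follows by integration. The remaining statements follow from the
Cauchy--Schwarz inequality, Lemma \ref{lem:volume} and Theorem
\ref{thm:gh}.
\end{proof}

\subsection{Einstein metrics}

For $\lambda\in\{-(n-1),0,n-1\}$, let $\E_\lambda$ be the set of metrics
with $\Ric=\lambda g$, normalized to have unit volume if $\lambda=0$. Let
$d_\E$ be the distance on $\E_\lambda/\D$ defined by the $L^2$ lengths of
paths in $\E_\lambda$. Clearly $d_\E\ge d_1$. In this case we can treat
bounded sequences as well as Cauchy sequences.

\begin{theorem}\label{thm:einstein}
Let $g_0,g\in\E_\lambda$ with $\ell:=d_\E([g_0],[g])<\infty$. Then
$\Vol(g)=\Vol(g_0)$, and the following hold.
\begin{enumerate}
\item If $\lambda=0$, then $\diam(g)\le16^ne^{C(n)\ell}\diam(g_0)$, and
the nonzero Laplace eigenvalues satisfy
\[
 \lambda_j(g)\ge c(n)\,e^{-2C(n)\ell}\,j^{2/n}\diam(g_0)^{-2}.
\]
\item If $\lambda<0$, then for $0<v<1$,
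\[
 \mu_g\{x\mid V_g(x,1)<v\}\le\frac{C(g_0)(1+\ell)^2}{(\log v)^2}.
\]
\end{enumerate}
For each $\lambda$, every $d_\E$-bounded sequence has a subsequence that
converges without loss of volume, and every $d_\E$-Cauchy sequence
converges in this sense. The limit is a smooth Einstein manifold outside
a closed set of Hausdorff codimension at least four. It is compact and
connected if $\lambda\ge0$.
\end{theorem}

\begin{proof}
The scalar curvature is constant along a path in $\E_\lambda$, so
\begin{equation}\label{eq:linscal}
 -\Delta\tr h_t+\dv\dv h_t-\lambda\tr h_t=0 .
\end{equation}
If $\lambda\ne0$, integration shows that the volume is constant. Part (1)
follows from Theorem \ref{thm:diam} and the bound
$\lambda_j\ge c(n)j^{2/n}\diam^{-2}$, which holds whenever $\Ric\ge0$
\cite[\S5]{LY86}.

Let $\lambda<0$. The operator $X\mapsto\dv\Lie_Xg_t$ is elliptic and
self-adjoint. Its kernel consists of the Killing fields, which vanish by
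Bochner's theorem. So there is a smooth family of vector fields $X_t$ with
$\dv(h_t+\Lie_{X_t}g_t)=0$. Pulling back by the isotopy that $X_t$
generates replaces $h_t$ by its orthogonal projection onto the
divergence-free tensors, and this does not increase the length. We may
therefore assume $\dv h_t=0$. Then \eqref{eq:linscal} forces
$\tr h_t=0$, so $\mu_t=\mu_0$. Lemma \ref{lem:key} with $r=1$ now gives
\[
 \|\log Z_1-\log Z_0\|_{L^2(\mu_0)}
 \le C\int_0^1\|a_t\|_{L^2(\mu_t)}\,dt\le C(n)L .
\]
By \eqref{eq:Z}, it follows that
$\|\log V_g(\cdot,1)\|_{L^2(\mu_g)}\le C(g_0)(1+\ell)$. Chebyshev's
inequality gives (2).

If $\lambda\ge0$, a bounded sequence has fixed volume and bounded
diameter, by (1) or by Myers' theorem. If $\lambda<0$, it satisfies (2).
In both cases it is tight. The remaining assertions follow from Lemma
\ref{lem:tight}, Theorem \ref{thm:completion}, and the regularity theorem
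of \cite{CN15} quoted in \S\ref{sec:comparison}.
\end{proof}

\section{Mapping tori}\label{sec:torus}

We now apply Lemma \ref{lem:key} on the universal cover. Throughout this
section $M$ is oriented, and $\varphi$ is an orientation-preserving
diffeomorphism.

\subsection{The Weil--Petersson metric}

Let us first check that $d_1$ extends the Weil--Petersson distance. We
normalize the latter so that the norm of a variation of hyperbolic metrics
is the $L^2$ norm of its transverse-traceless part \cite{Tro92}.

\begin{proposition}\label{prop:wp}
Let $M$ be a surface of genus at least two, and let $\D$ consist of the
diffeomorphisms homotopic to the identity. Then Teichm\"uller space, with
the Weil--Petersson distance, is isometrically embedded in
$(\M_1/\D,d_1)$.
\end{proposition}

\begin{proof}
A path in Teichm\"uller space lifts to a path of hyperbolic metrics of the
same length. Conversely, write a path in $\M_1$ as
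$g_t=e^{2f_t}\hat g_t$, with $\hat g_t$ hyperbolic. The curvature bound
reads $e^{2f_t}\ge1+\Delta_{\hat g_t}f_t$, so $f_t\ge0$ by the minimum
principle. (This is Ahlfors' Schwarz lemma.) The traceless parts of $g_t'$
and $\hat g_t'$ have equal pointwise norms, and
$\mu_{\hat g_t}\le\mu_{g_t}$. Hence the Weil--Petersson length of
$\hat g_t$ is at most $L(g_t)$.
\end{proof}

\subsection{Simplicial volume}

Let $\hat M$ be the universal cover, $\pi$ its deck group, and
$\hat\varphi$ a lift of $\varphi$. Let $\Gamma$ be the group of
diffeomorphisms of $\hat M\times\R$ generated by $\pi$ and
$\tau(x,t):=(\hat\varphi^{-1}(x),t+2)$. The quotient is the mapping torus
$M_\varphi$, and $\Gamma=\pi_1(M_\varphi)$.

By a \emph{partition} we mean a locally finite, locally Lipschitz
partition of unity $(S_\gamma)_{\gamma\in\Gamma}$ on $\hat M\times\R$
with $S_{\gamma'\gamma}\circ\gamma'=S_\gamma$. We regard it as an
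equivariant map $S$ into $\ell^1(\Gamma)$. The next lemma is Gromov's
smoothing inequality \cite[\S2.4]{Gro82}, with the $t$-direction kept
separate.

\begin{lemma}\label{lem:smoothing}
Let $g_t$, $t\in[0,2]$, be a path of metrics on $M$. Let $S$ be a
partition such that $S(\cdot,t):(\hat M,g_t)\to\ell^1(\Gamma)$ is
$\Lambda$-Lipschitz for each $t\in[0,2]$. Then
\[
 \|M_\varphi\|_\Delta\le(n+1)!\,\Lambda^n
 \int_0^2\int_F\|\partial_tS\|_{\ell^1}\,d\mu_t\,dt .
\]
\end{lemma}

\begin{proof}
By Gromov's duality and mapping theorems \cite{Gro82},
$\|M_\varphi\|_\Delta$ is the supremum of
$\langle[c],[M_\varphi]\rangle$ over all alternating $\Gamma$-invariant
cocycles $c:\Gamma^{n+2}\to[-1,1]$. For such a cocycle, the form
\[
 \omega:=\sum c(\gamma_0,\dots,\gamma_{n+1})\,
 S_{\gamma_0}\,dS_{\gamma_1}\wedge\dots\wedge dS_{\gamma_{n+1}}
\]
descends to $M_\varphi$. It is the pullback under $S$ of the Whitney form
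of $c$ on the full simplex with vertex set $\Gamma$. The Whitney form is
closed, and its integral over an $(n+1)$-face is the value of $c$ on that
face.

Any two partitions are linearly homotopic, so $\int_{M_\varphi}\omega$
does not depend on $S$, by Stokes' theorem. To compute it, triangulate
$M_\varphi$, label the lifted vertices equivariantly by elements of
$\Gamma$, and let $S$ be the resulting simplicial map. We find that
$\int_{M_\varphi}\omega=\langle[c],[M_\varphi]\rangle$. Finally, for the
given $S$ and a $g_t$-orthonormal frame $e_1,\dots,e_n$, we have
$|\omega(\partial_t,e_1,\dots,e_n)|\le
(n+1)!\,\Lambda^n\|\partial_tS\|_{\ell^1}$ almost everywhere.
\end{proof}

\begin{theorem}\label{thm:torus}
If $g_t$ is a path in $\M_1$ with $g_1=\varphi^*g_0$, then
\[
 \|M_\varphi\|_\Delta\le C(n)\int_0^1\int_M|h_t|\,d\mu_t\,dt
 \le C(n)\max_t\sqrt{\Vol(g_t)}\;L(g_t).
\]
\end{theorem}

\begin{proof}
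Let $m^x_t$ be the measures of \S\ref{sec:averaged} on $\hat M$, with
$r=1$. For $t\in[0,1]$, set $S_\gamma(x,t):=m^x_t(\gamma F)$ if
$\gamma\in\pi$, and $S_\gamma(x,t):=0$ otherwise. Set
$S(x,2):=\tau\cdot S(\hat\varphi(x),0)$. For $t\in[1,2]$, interpolate
linearly between $S(\cdot,1)$ and $S(\cdot,2)$, and put $g_t:=g_1$. This
map is $\pi$-equivariant, and its values at $t=0$ and $t=2$ match under
$\tau$. It therefore extends to a partition.

The map $\hat\varphi$ is an isometry from $g_1$ to $g_0$. So Lemma
\ref{lem:key}(1) gives the hypothesis of Lemma \ref{lem:smoothing}, with
$\Lambda=C(n)$. By Lemma \ref{lem:key}(2), we have
$\|\partial_tS\|_{\ell^1}\le Ca_t$ for $t\in[0,1]$, and clearly
$\|\partial_tS\|_{\ell^1}\le2$ for $t\in[1,2]$. Using Lemma
\ref{lem:key}(3) with $p=1$, we obtain
\[
 \|M_\varphi\|_\Delta
 \le C(n)\Big(\int_0^1\int_M|h_t|\,d\mu_t\,dt+\Vol(g_0)\Big).
\]

To remove the last term, apply this inequality to $\varphi^k$ and the
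concatenation of the paths $g_t,\varphi^*g_t,\dots,(\varphi^{k-1})^*g_t$.
The integral is multiplied by $k$. So is the simplicial volume, since
$M_{\varphi^k}$ is a $k$-fold cover of $M_\varphi$. Now divide by $k$ and
let $k\to\infty$.
\end{proof}

If $\varphi$ is a pseudo-Anosov map of a surface $\Sigma$, then
$\|\Sigma_\varphi\|_\Delta$ is proportional to the hyperbolic volume. The
theorem bounds this volume by $C\sqrt{|\chi(\Sigma)|}$ times the
Weil--Petersson translation length of $\varphi$. The maps
$\varphi\times\mathrm{id}$ on products of $\Sigma$ with closed oriented
hyperbolic manifolds show that the left-hand side can be positive for
every $n\ge4$.

\section{The converse in dimension three}\label{sec:three}

Let $n=3$, and let $\D$ be the full diffeomorphism group. We show that the
Ricci flow has uniformly small $L^2$ length for short times, and that its
time-$t$ map is uniformly continuous for our distances. Together with
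Theorem \ref{thm:gh}, these two facts identify the Cauchy sequences.

We use the following theorem of Simon \cite{Sim12}. There are
$T\le1\le K$, depending only on $\kappa,D,v$, such that the Ricci flow
$g(t)$ starting at any $g\in\K(\kappa,D,v)$ exists on $[0,T]$ and
satisfies
\begin{equation}\label{eq:simon}
 \Ric\ge-K,\qquad|\Rm|\le K/t,\qquad V_{g(t)}(x,1)\ge1/K .
\end{equation}
The first bound also gives $\diam(g(t))\le e^KD$. We put
$\kappa':=\max(\kappa,K)$.

\subsection{The length of the Ricci flow}

A crude integral estimate is enough for our purpose. Compare the $L^q$
bound for $q<1$, due to Jiang and Naber, that is reported in
\cite{Nab20}.

\begin{lemma}\label{lem:length}
For $g\in\K(\kappa,D,v)$ and $t\le T$, the Ricci flow on $[0,t]$ has
$L^2$ length at most $C(\kappa,D,v)\,t^{1/16}$.
\end{lemma}

\begin{proof}
We claim that a metric in a fixed class $\K(\kappa,D,v)$ with
$|\Rm|\le s^{-4}$, where $s\le1$, satisfies
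\begin{equation}\label{eq:L1}
 \int_M|\Ric|\,d\mu\le Cs^{-7/2}.
\end{equation}
By \eqref{eq:simon}, we can apply this to $g(t)$ with $s^4=t/K$. It gives
$\|\Ric\|_{L^2}^2\le Cs^{-15/2}\le Ct^{-15/8}$, and the lemma follows by
integration.

To prove the claim, we may assume that $s$ is small. After rescaling by a
fixed factor, we may assume that $\kappa$ is small too. We need two known
results. The first is the canonical Reifenberg theorem
\cite[Thm.~7.10]{CJN21}. It provides $\delta>0$ such that if
$\Ric\ge-\delta$ and $B(x,4)$ is $\delta$-close to a Euclidean ball in the
Gromov--Hausdorff sense, then there is a harmonic map $u:B(x,2)\to\R^3$
with
\begin{equation}\label{eq:reif}
 \tfrac23\,\rho(y,z)^{4/3}\le|u(y)-u(z)|\le\tfrac43\,\rho(y,z)
 \qquad\text{for }y,z\in B(x,1).
\end{equation}
Call $x\in M$ \emph{good} if this hypothesis holds at $x$ for the metric
$s^{-2}g$.

The second is the volume bound for the top effective singular stratum
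\cite[Thm.~1.3]{CN13}. For small $\eta>0$, it says that outside a set of
volume $C_\eta s^{1-\eta}$, every point is the center of a ball, of some
radius $s'\in[8s,1]$, that is $\eta s'$-close to a Euclidean ball. Almost
Euclidean balls remain almost Euclidean at all smaller scales
\cite[Appendix~1]{CC97}. So the points that are not good have volume at
most $Cs^{1/2}$, and they contribute at most $Cs^{-7/2}$ to
\eqref{eq:L1}.

Let $x$ be good, and work with the metric $s^{-2}g$. It has
$|\Rm|\le s^{-2}$ and is noncollapsed, so its injectivity radius and
$C^{1,1/2}$-harmonic radius are at least $cs$. Since $|du|\le C$ on
$B(x,1)$, elliptic estimates give $|\nabla^2u|\le C/s$ on $B(x,3/4)$. Let
$e$ be a unit vector at a point of $B(x,1/2)$. Applying \eqref{eq:reif} to
the geodesic of length $l\le cs$ in the direction $e$, we get
\[
 |du(e)|\ge\tfrac23\,l^{1/3}-Cl/s .
\]
Taking $l$ to be a small multiple of $s^{3/2}$ gives $|du(e)|^2\ge cs$.

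Let $\chi\ge0$ be a cutoff function, supported in $B(x,1/2)$ and equal to
$1$ on $B(x,1/4)$, with $\chi+|\Delta\chi|\le C$
\cite[Thm.~6.33]{CC96}. By Bochner's formula,
\[
 \int\chi\sum_i\Ric(\nabla u_i,\nabla u_i)
 \le\frac12\int|du|^2\,\Delta\chi\le C .
\]
Since $\Ric\ge-\delta$ and $\sum_idu_i\otimes du_i\ge cs$, it follows that
$\int_{B(x,1/4)}|\Ric|\le C/s$. For the original metric, this reads
$\int_{B(x,s/4)}|\Ric|\le C$. The good points are covered by $Cs^{-3}$
such balls, which proves \eqref{eq:L1}.
\end{proof}

\subsection{Flowing a path of metrics}

The algebraic inequality in the next proof is closely related to the
pinching estimate of Anderson--Chow \cite{AC05}; see also \cite{DSS22}.

\begin{lemma}\label{lem:lipschitz}
Let $g_s$, $s\in[0,1]$, be a path in $\K(\kappa,D,v)$, and let $g_s(t)$ be
the Ricci flow starting at $g_s$. Then for $0<t\le T$,
\[
 d_{\kappa'}([g_0(t)],[g_1(t)])\le C(\kappa,D,v,t)\,L(g_s).
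\]
\end{lemma}

\begin{proof}
We use the linearized form of DeTurck's trick. Let
$Y(k):=\dv k-\frac12\nabla\tr k$, so that $Y(\Lie_Xg)=\Delta X+\Ric(X)$.
The tensor $k:=\partial_sg_s(t)$ satisfies
$\partial_tk=\Delta_Lk-\Lie_{Y(k)}g$, where $\Delta_L$ is the Lichnerowicz
Laplacian. Let $X=X_s(t)$ solve the linear parabolic equation
\[
 \partial_tX=\Delta X+\Ric(X)-Y(k),\qquad X(0)=0,
\]
and put $h:=k-\Lie_Xg$. Then $\partial_tX=-Y(h)$. By the diffeomorphism
invariance of the Ricci tensor, it follows that $\partial_th=\Delta_Lh$.
Moreover, $h(0)=\partial_sg_s$.

At a given point, diagonalize $h$, with eigenvalues $h_i$, and let
$K_{ij}$ be the sectional curvatures of the coordinate planes. Then
\[
 (\partial_t-\Delta)|h|^2=-2|\nabla h|^2+4\sum_{i\ne j}K_{ij}h_ih_j .
\]
In dimension three, comparing coefficients shows that
\[
 \scal|h|^2-2\sum_{i\ne j}K_{ij}h_ih_j
 =\sum_i\Ric_{ii}\,(\tr h-2h_i)^2 ,
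\]
and the right-hand side is at least $-4K|h|^2$. So for $\eta>0$, the
function $f:=(|h|^2+\eta)^{1/2}$ satisfies
$(\partial_t-\Delta)f\le(\scal+4K)f$. Since
$\partial_t\mu=-\scal\mu$, integrating and letting $\eta\to0$ gives
\[
 \|h(t)\|_{L^1}\le e^{4Kt}\|h(0)\|_{L^1}\le C\|\partial_sg_s\|_{L^2}.
\]

On $[t/2,t]$ the flow has bounded geometry, by \eqref{eq:simon}. The
parabolic mean value inequality, applied to $f$, therefore improves this
to $\sup|h(t)|\le C(t)\|\partial_sg_s\|_{L^2}$. Now fix $t$, and pull back
the path $s\mapsto g_s(t)$ by the isotopy that $-X_s(t)$ generates. The
new path lies in $\M_{\kappa'}$, and its speed is $\|h(t)\|_{L^2}$.
\end{proof}

\subsection{Cauchy sequences}

\begin{theorem}\label{thm:three}
Let $n=3$. The set $\K(\kappa,D,v)/\D$ is totally bounded with respect to
$d_{\kappa'}$. A sequence $[g_k]$ in this set is $d_{\kappa'}$-Cauchy if
and only if, after pullback by diffeomorphisms, the Ricci flows $g_k(t)$
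converge smoothly on compact subsets of $M\times(0,T)$. If $\kappa=0$ and
$\pi_1(M)$ is finite, both statements hold with $\kappa'=0$.
\end{theorem}

\begin{proof}
Suppose that $g_k(t)\to g(t)$. The limit satisfies the strict inequality
$\Ric>-2\kappa'$. So for fixed $t$ and large $k$, the linear path from
$g_k(t)$ to $g(t)$ lies in $\M_{\kappa'}$, and its length tends to zero.
By Lemma \ref{lem:length},
\begin{equation}\label{eq:limit}
 \limsup_{k\to\infty}d_{\kappa'}([g_k],[g(t)])\le Ct^{1/16}.
\end{equation}
Since $t$ is arbitrary, $[g_k]$ is Cauchy. By \eqref{eq:simon} and
Hamilton's compactness theorem \cite{Ham95}, every sequence in
$\K(\kappa,D,v)$ has a subsequence whose flows converge after pullback.
This proves total boundedness.

If $\kappa=0$, then all these flows have $\Ric\ge0$. At positive times
such a flow has $\Ric>0$ unless its universal cover splits off a line
\cite{Ham86}, and this cannot happen if $\pi_1(M)$ is finite. In that case
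the same argument works with $\kappa'=0$.

Conversely, let $[g_k]$ be $d_{\kappa'}$-Cauchy, and let $g(t)$ and
$\hat g(t)$ be two subsequential limits of its flows. By Theorem
\ref{thm:gh}, short paths in $\M_{\kappa'}$ that start at $g_k$ stay in
$\K(\kappa',2D,v/2)$. We apply Lemma \ref{lem:lipschitz} to this larger
class, and then Theorem \ref{thm:gh} to the flowed metrics. This shows
that $d_{GH}(g_k(t),g_l(t))\to0$ as $k,l\to\infty$, for each small $t>0$.
Hence the compact set of isometries from $g(t)$ to $\hat g(t)$ is nonempty
for all small $t$.

By uniqueness of the Ricci flow from smooth initial data, these sets
decrease as $t\downarrow0$, so they have a common element. Thus all
subsequential limits agree up to a diffeomorphism, and the whole sequence
of flows converges after pullback.
\end{proof}

In particular, every Gromov--Hausdorff limit of metrics in
$\K(\kappa,D,v)$ is the limit space of a point in the completion of
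$\M_{\kappa'}/\D$. For $\kappa=0$, we obtain the following description of
the completion. Note that the volume extends continuously to it, by Lemma
\ref{lem:volume}.

\begin{corollary}\label{cor:three}
Let $M$ be a closed $3$-manifold with finite fundamental group. Consider
the Ricci flows $g(t)$, $0<t<T_{\max}$, on $M$ that have $\Ric\ge0$ and
bounded diameter, up to pullback by diffeomorphisms. The map
$g(\cdot)\mapsto\lim_{t\to0}[g(t)]$ is a bijection from the set of these
flows onto the set of points of positive volume in the completion of
$(\M_0/\D,d_0)$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:diam}, a Cauchy sequence representing a point of
positive volume lies in some $\K(0,D,v)$. By Theorem \ref{thm:three}, it
has a limit flow. Interlacing two equivalent sequences shows that this
flow depends only on the point. By \eqref{eq:limit}, the point is
recovered from the flow as $\lim_{t\to0}[g(t)]$.

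It remains to see that every flow in the statement arises in this way. Its
volume is nonincreasing, so the metrics $g(1/k)$, for large $k$, lie in
some $\K(0,D,v)$. Their flows converge to $g(t)$, and hence they form a
Cauchy sequence with this limit flow.
\end{proof}

\section{Outlook}\label{sec:outlook}

The main question left open here is the converse of Theorem
\ref{thm:einstein}. Within one component of an Einstein moduli space, does
every noncollapsing degeneration occur at finite $L^2$ distance? For
Ricci-flat metrics, a positive answer together with Theorem
\ref{thm:diam} would make infinite distance equivalent to collapse. A
related question is whether $\K(\kappa,D,v)/\D$ is totally bounded for
some $d_{\kappa'}$ when $n\ge4$.

One may also ask how much a point of the completion remembers beyond its
limit space. In the setting of Corollary \ref{cor:three}, this amounts to
the uniqueness problem for Ricci flows from singular initial data, on
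which see \cite{FLS26}.

Finally, we do not expect the exponent $2/(n+1)$ to be optimal. And while
Remark \ref{rmk:scalar} rules out Gromov--Hausdorff control under a lower
scalar curvature bound, it does not decide whether the corresponding path
distance separates isometry classes.

\begin{thebibliography}{CoN12}

\bibitem[AC05]{AC05} G.~Anderson and B.~Chow, \emph{A pinching estimate
for solutions of the linearized Ricci flow system on 3-manifolds}, Calc.
Var. Partial Differential Equations \textbf{23} (2005).

\bibitem[And92]{And92} M.~T. Anderson, \emph{The $L^2$ structure of moduli
spaces of Einstein metrics on 4-manifolds}, Geom. Funct. Anal. \textbf{2}
(1992), 29--89.

\bibitem[BB16]{BB16} J.~Brock and K.~Bromberg, \emph{Inflexibility,
Weil--Petersson distance, and volumes of fibered 3-manifolds}, Math. Res.
Lett. \textbf{23} (2016).

\bibitem[Bro03]{Bro03} J.~Brock, \emph{Weil--Petersson translation
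distance and volumes of mapping tori}, Comm. Anal. Geom. \textbf{11}
(2003).

\bibitem[CC96]{CC96} J.~Cheeger and T.~H. Colding, \emph{Lower bounds on
Ricci curvature and the almost rigidity of warped products}, Ann. of Math.
\textbf{144} (1996).

\bibitem[CC97]{CC97} J.~Cheeger and T.~H. Colding, \emph{On the structure
of spaces with Ricci curvature bounded below.~I}, J. Differential Geom.
\textbf{46} (1997).

\bibitem[CJN21]{CJN21} J.~Cheeger, W.~Jiang and A.~Naber,
\emph{Rectifiability of singular sets of noncollapsed limit spaces with
Ricci curvature bounded below}, Ann. of Math. \textbf{193} (2021).

\bibitem[Cla13]{Cla13} B.~Clarke, \emph{Geodesics, distance, and the
CAT(0) property for the manifold of Riemannian metrics}, Math. Z.
\textbf{273} (2013); arXiv:1011.1521.

\bibitem[CN13]{CN13} J.~Cheeger and A.~Naber, \emph{Lower bounds on Ricci
curvature and quantitative behavior of singular sets}, Invent. Math.
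\textbf{191} (2013); arXiv:1103.1819.

\bibitem[CN15]{CN15} J.~Cheeger and A.~Naber, \emph{Regularity of Einstein
manifolds and the codimension 4 conjecture}, Ann. of Math. \textbf{182}
(2015).

\bibitem[Col97]{Col97} T.~H. Colding, \emph{Ricci curvature and volume
convergence}, Ann. of Math. \textbf{145} (1997).

\bibitem[CoN12]{CoN12} T.~H. Colding and A.~Naber, \emph{Sharp H\"older
continuity of tangent cones for spaces with a lower Ricci curvature bound
and applications}, Ann. of Math. \textbf{176} (2012).

\bibitem[DSS22]{DSS22} A.~Deruelle, F.~Schulze and M.~Simon, \emph{Initial
stability estimates for Ricci flow and three dimensional Ricci-pinched
manifolds}, arXiv:2203.15313.

\bibitem[Ebi70]{Ebi70} D.~G. Ebin, \emph{The manifold of Riemannian
metrics}, Proc. Sympos. Pure Math. \textbf{15}, Amer. Math. Soc., 1970.

\bibitem[FLS26]{FLS26} L.~Flower, M.-C. Lee and F.~Schulze,
\emph{Uniqueness of Ricci flows from singular initial data},
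arXiv:2611.06814.

\bibitem[Gro82]{Gro82} M.~Gromov, \emph{Volume and bounded cohomology},
Publ. Math. IH\'ES \textbf{56} (1982).

\bibitem[Ham86]{Ham86} R.~S. Hamilton, \emph{Four-manifolds with positive
curvature operator}, J. Differential Geom. \textbf{24} (1986).

\bibitem[Ham95]{Ham95} R.~S. Hamilton, \emph{A compactness property for
solutions of the Ricci flow}, Amer. J. Math. \textbf{117} (1995).

\bibitem[KM18]{KM18} S.~Kojima and G.~McShane, \emph{Normalized entropy
versus volume for pseudo-Anosovs}, Geom. Topol. \textbf{22} (2018).

\bibitem[KW11]{KW11} V.~Kapovitch and B.~Wilking, \emph{Structure of
fundamental groups of manifolds with Ricci curvature bounded below},
arXiv:1105.5955.

\bibitem[Lee16]{Lee16} T.-J. Lee, \emph{A Hodge theoretic criterion for
finite Weil--Petersson degenerations over a higher dimensional base},
arXiv:1604.06914.

\bibitem[LY86]{LY86} P.~Li and S.-T. Yau, \emph{On the parabolic kernel of
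the Schr\"odinger operator}, Acta Math. \textbf{156} (1986).

\bibitem[Mas76]{Mas76} H.~Masur, \emph{The extension of the
Weil--Petersson metric to the boundary of Teichm\"uller space}, Duke Math.
J. \textbf{43} (1976).

\bibitem[Mio26]{Mio26} W.~Mio, \emph{The metric quotient of the Ebin
distance by diffeomorphisms is a ray}, arXiv:2612.03599.

\bibitem[Mon26]{Mon26} J.~Monnee, \emph{No shortcuts to infinity:
Weil--Petersson distance in Calabi--Yau complex structure moduli space},
arXiv:2610.00470.

\bibitem[Nab20]{Nab20} A.~Naber, \emph{Conjectures and open questions on
the structure and regularity of spaces with lower Ricci curvature bounds},
SIGMA \textbf{16} (2020).

\bibitem[OV07]{OV07} H.~Ooguri and C.~Vafa, \emph{On the geometry of the
string landscape and the swampland}, Nuclear Phys. B \textbf{766} (2007).

\bibitem[Rud26]{Rud26} C.~G. Rudd, \emph{Scalar curvature, volume, and
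Weil--Petersson translation length}, arXiv:2610.21885.

\bibitem[Sim12]{Sim12} M.~Simon, \emph{Ricci flow of non-collapsed three
manifolds whose Ricci curvature is bounded from below}, J. Reine Angew.
Math. \textbf{662} (2012); arXiv:0903.2142.

\bibitem[Tak15]{Tak15} S.~Takayama, \emph{On moderate degenerations of
polarized Ricci-flat K\"ahler manifolds}, J. Math. Sci. Univ. Tokyo
\textbf{22} (2015).

\bibitem[Tos15]{Tos15} V.~Tosatti, \emph{Families of Calabi--Yau manifolds
and canonical singularities}, Int. Math. Res. Not. (2015).

\bibitem[Tro92]{Tro92} A.~J. Tromba, \emph{Teichm\"uller theory in
Riemannian geometry}, Birkh\"auser, 1992.

\bibitem[TW15]{TW15} G.~Tian and B.~Wang, \emph{On the structure of almost
Einstein manifolds}, J. Amer. Math. Soc. \textbf{28} (2015).

\bibitem[Wan97]{Wan97} C.-L. Wang, \emph{On the incompleteness of the
Weil--Petersson metric along degenerations of Calabi--Yau manifolds},
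Math. Res. Lett. \textbf{4} (1997).

\bibitem[Zha16]{Zha16} Y.~Zhang, \emph{Completion of the moduli space for
polarized Calabi--Yau manifolds}, J. Differential Geom. \textbf{103}
(2016); arXiv:1410.2979.

\end{thebibliography}

\end{document}
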